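\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bp}{\mathbf p}
\newcommand{\rr}{\mathsf r}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\musrb}{\mu_{\mathrm{SRB}}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

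\title[Typical dispersing billiards at negative temperature]{Thermodynamic formalism for typical dispersing billiards at negative temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every finite horizon Sinai billiard map $T$ on the two-torus, in the sense of prevalence, we show that $-t\log J^uT+g$ has a unique equilibrium state for every $t\in(-\frac12,\infty)$ and every H\"older function $g$. This measure is $T$-adapted, fully supported and exponentially mixing. The pressure is finite for all real $t$ and analytic on $(-\frac12,\infty)$. The theorem of Baladi and Demers covers an interval $(0,t_*)$. For $t<0$ the potential is unbounded above, and some tables have infinite pressure. The proof rests on an inequality for typical tables: along a convergent sequence of invariant measures, the part of the Lyapunov exponent which escapes to grazing collisions is at most twice the jump in entropy.
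\end{abstract}
\maketitle

\section{Introduction and Statement of Main Results}

\subsection{Set-up}

A Sinai table is a set $Q=\mathbb T^2\setminus\bigcup_{i=1}^\Omega\mathcal O_i$, where the scatterers $\mathcal O_i$ are disjoint convex bodies with $C^3$ boundaries of curvature $\mathcal K>0$. All tables have \emph{finite horizon}: each straight line meets the interior of a scatterer. By compactness, so does each segment of some fixed length $\bar\tau$.

The collision map $T$ is a bijection of $M=\partial Q\times[-\frac\pi2,\frac\pi2]$. The coordinates are arclength $r$ and the angle $\vf$ from the normal to the outgoing velocity. Put
\[
\cS_0=\{|\vf|=\tfrac\pi2\},\qquad \cS_{\pm n}=\bigcup_{i=0}^nT^{\mp i}\cS_0,\qquad M'=M\setminus\bigcup_{n\in\bZ}\cS_n .
\]
The unstable Jacobian $J^uT$ is defined on $M'$, and is comparable to $1/\cos\vf\circ T$. For an invariant probability measure $\mu$, let $\chi(\mu)=\int\log J^uT\,d\mu$ if $\mu(M')=1$, and $\chi(\mu)=\infty$ otherwise. The measure is \emph{$T$-adapted} if $\int|\log\dist(x,\cS_{\pm1})|\,d\mu<\infty$. The smooth invariant measure is denoted by $\musrb$. Our general reference is \cite{CM}.

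We lift each scatterer to the plane and identify $Q$ with the $\Omega$-tuple of support functions. For $3\le k\le\infty$, the finite horizon tables of class $C^k$ then form an open subset $\cQ^k$ of $C^k(\bR/2\pi\bZ)^\Omega$. A subset of this space is \emph{shy} if it lies in a Borel set all of whose translates are null for one compactly supported probability measure. Countable unions of shy sets are shy, and shy sets have empty interior \cite{HSY}. \emph{Almost every} table means every table outside a shy set. Each shy set below is a countable union of sets which are Lebesgue null in all translates of some finite-dimensional space of trigonometric polynomials.

\subsection{Potentials and Pressure. Theorems \ref{thm:main} and \ref{thm:usc}}

For $t\in\bR$ and a H\"older function $g:M\to\bR$, the pressure is
\[
P(t,g)=\sup_\mu\Bigl\{h_\mu-t\chi(\mu)+\int g\,d\mu\Bigr\},\qquad P(t)=P(t,0),
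\]
where $\mu$ runs over the $T$-invariant probability measures and $0\cdot\infty=0$. A measure attaining the supremum is an \emph{equilibrium state}.

For $t$ near $1$, equilibrium states were obtained in \cite{CWZ} from a Young tower. Baladi and Demers \cite{BD2} treated every table for $t\in(0,t_*)$, where
\[
t_*=\sup\{t>0:P(t)>-t\log\Lambda\},\qquad \Lambda=1+2\tau_{\min}\mathcal K_{\min},
\]
and $\tau_{\min}$ is the shortest free path. They proved that the equilibrium state is unique, adapted, fully supported and exponentially mixing, and that $P$ is analytic. Their variational principle also allows $C^1$-small $g$. The survey \cite{DL} presents the same range.

At $t=0$, the measure of maximal entropy was constructed in \cite{BD1} under a sparse recurrence condition, which Climenhaga and Day \cite{CD} removed. Polynomial mixing rates are given in \cite{DK}, and some bounded potentials are treated in \cite{Ca}, under conditions of the same kind. For the coding and uniqueness of adapted measures, see \cite{LM,LOP}.

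For $t<0$ the potential rewards nearly grazing collisions, and we know of no earlier construction of equilibrium states. Climenhaga, Demers, Lima and Zhang \cite{CDLZ} showed that a periodic orbit with a single grazing collision produces a phase transition at $t=0$, with infinite pressure for $t<0$. A theorem for negative $t$ must therefore exclude some tables. We show that excluding a shy set is enough.

\begin{theorem}[Thermodynamic Formalism for $t>-\frac12$]\label{thm:main}
Let $3\le k\le\infty$. For almost every $Q\in\cQ^k$, the following holds for all H\"older functions $g:M\to\bR$.
\begin{itemize}
\item[a)] $P(t,g)$ is finite for every $t\in\bR$.
\item[b)] For every $t\in(-\frac12,\infty)$, the potential $-t\log J^uT+g$ has a unique equilibrium state $\mu_{t,g}$. It is $T$-adapted and nonatomic, has positive entropy and full support, and has exponential decay of correlations for H\"older observables.
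\item[c)] The function $t\mapsto P(t,g)$ is real analytic on $(-\frac12,\infty)$, with derivative $-\chi(\mu_{t,g})$.
\end{itemize}
\end{theorem}

Thus a typical table has no phase transition at $t=0$, and the endpoint $-\frac12$ does not depend on the table. The interval of \cite{BD2} is also extended to the right, since $t_*<\infty$ for these tables (Remark~\ref{rem:tstar}). Our second result explains why equilibrium states exist.

\begin{theorem}[Semicontinuity of the Free Energy]\label{thm:usc}
For almost every $Q\in\cQ^k$, all $T$-invariant probability measures are $T$-adapted, and $\sup_\mu\chi(\mu)<\infty$. Moreover, for each $t>-\frac12$, the function $\mu\mapsto h_\mu-t\chi(\mu)$ is upper semicontinuous in the weak topology.
\end{theorem}

The proof has three steps.
\begin{itemize}
\item We continue orbits smoothly through grazing collisions, keeping their symbolic sequence fixed (Section~\ref{sec:model}). For almost every table, each tangency is destroyed at first order by some deformation (Section~\ref{sec:trans}).
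\item We show that, for almost every table, an approach to a tangency at distance $e^{-D}$ costs at least $D/2$ in entropy, however such approaches cluster in time (Proposition~\ref{prop:tame}). This is the main step.
\item We construct first return maps which are full shifts. The entropy cost forces their return times to have exponential tails (Section~\ref{sec:eq}).
\end{itemize}

We do not know whether $-\frac12$ is optimal. The integral $\int(J^uT)^{1-t}d\musrb$ is finite exactly when $t>-1$, which suggests that the true threshold is $-1$. We do not prove this. The factor $2$ is lost because each stretch of orbit between near-tangencies is adjacent to two of them, and we use only one constraint at a time. We also make no claim about any individual table.

Several ideas are borrowed. Support function coordinates for billiards appear in the work of Bialy and Mironov \cite{BM}. The dimension count in Proposition~\ref{prop:trans} is in the spirit of Petkov and Stoyanov \cite{PS}. Inequalities which charge a loss of compactness to entropy occur in \cite{ELMV} for cusp excursions, and in \cite{BCS1} for Lyapunov exponents of surface diffeomorphisms. The passage from tightness to exponential tails follows the strong positive recurrence approach of Buzzi, Crovisier and Sarig \cite{BCS2}.

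Throughout, $C$ and $c$ denote positive constants which may change from line to line.

\section{A Symbolic Model Through Grazing Collisions}\label{sec:model}

\subsection{Segments. The Shift $\Sigma$}

From now on a scatterer is a lift $B\subset\bR^2$, with support function $\varsigma_B$. Put $e(\psi)=(\cos\psi,\sin\psi)$ and $e^\perp(\psi)=e(\psi+\frac\pi2)$. The point of $\partial B$ with outer normal $e(\psi)$ is
\[
q_B=\varsigma_Be+\varsigma_B'e^\perp,\qquad\text{and}\qquad q_B'=R_Be^\perp,\quad R_B=\varsigma_B+\varsigma_B''=1/\mathcal K .
\]

Fix a table $Q_0$. The choices and constants of this section are uniform on a small $C^3$ neighbourhood of $Q_0$. Let $\tau_0>0$ bound the distance between scatterers from below, and let $\bar R$ bound $R_B$ from above. Set
\[
\eta=\min\Bigl\{1,\frac{\tau_0}{8\bar R}\Bigr\},\qquad J=[-\tfrac\pi2-\eta,\tfrac\pi2+\eta],\qquad \lambda=\frac{4\bar R}{4\bar R+\tau_0}<1 .
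\]
Up to translation, there are finitely many ordered pairs $(B,B')$ of distinct scatterers of $Q_0$ at distance at most $\bar\tau+2$. For each, fix a compact interval $I\subset[-2\pi,2\pi]$ of length less than $\pi$ whose interior contains the directions of all vectors from $B$ to $B'$. For $\alpha\in I$ and $\phi,\phi'\in J$, put
\[
F(\alpha,\phi,\phi')=\bigl\langle q_{B'}(\alpha+\pi+\phi')-q_B(\alpha-\phi),\,e^\perp(\alpha)\bigr\rangle .
\]
For $|\phi|,|\phi'|\le\frac\pi2$, the equation $F=0$ says that a ray of direction $\alpha$ leaves $B$ with angle $\phi$ and is reflected by $B'$ with angle $\phi'$.

\begin{lemma}\label{lem:A}
The equation $F=0$ has a unique solution $\alpha=A(\phi,\phi')\in I$. It is a $C^1$ function of $(\phi,\phi',Q)$, and
\[
|\partial_\phi A|+|\partial_{\phi'}A|\le\lambda,\qquad |\alpha-A(\phi,\phi')|\le C|F(\alpha,\phi,\phi')|\quad\forall\alpha\in I .
\]
\end{lemma}

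\begin{proof}
Write $q_{B'}(\alpha+\pi+\phi')-q_B(\alpha-\phi)=\tau e(\alpha)+Fe^\perp(\alpha)$. Put $u=R_B(\alpha-\phi)\cos\phi$ and $u'=R_{B'}(\alpha+\pi+\phi')\cos\phi'$. Then $u,u'\ge-\tau_0/8$, and
\begin{equation}\label{eq:dF}
\partial_\phi F=u,\qquad\partial_{\phi'}F=-u',\qquad\partial_\alpha F=-(\tau+u+u').
\end{equation}
The vector $\tau e+Fe^\perp$ has length at least $\tau_0$ and its direction is interior to $I$. As $|I|<\pi$, the function $F$ is positive at the left end of $I$ and negative at the right end. For the same reason, $\tau\ge\tau_0/2$ wherever $|F|$ is small, and there $\partial_\alpha F\le-\tau_0/4$. This gives the unique zero, its smoothness and the second inequality. At the zero, $\tau\ge\tau_0$, so $\tau+u+u'\ge|u|+|u'|+\tau_0/2$. The first inequality follows.
\end{proof}

Let $\cA$ be the finite alphabet of triples $(B,B',\iota)$, where $(B,B')$ is a pair as above and $\iota\in\{-3,\dots,3\}\cup\{+,-\}$. Let $\Sigma\subset\cA^\bZ$ consist of the sequences in which the second scatterer of each letter is a translate of the first scatterer of the next. The shift is $\sigma$, and the distance between $\omega$ and $\omega'$ is $\lambda^{\min\{|n|:\omega_n\ne\omega'_n\}}$. Each $\omega\in\Sigma$ gives a chain of scatterers $(B_n)$ in the plane, once we take $B_0$ among the chosen lifts.

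Let $\Pi:\bR\to J$ be the nearest point projection. Consider the following equations for $(\vf_n)\in J^\bZ$:
\begin{equation}\label{eq:model}
\alpha_n=A_{\omega_n}(\vf_n,\vf_{n+1}),\qquad
\vf_n=\begin{cases}\Pi\bigl(\frac12(\alpha_n-\alpha_{n-1}-\pi)+\pi\iota_n\bigr)&\text{if }\iota_n\in\bZ,\\ \pm\frac\pi2&\text{if }\iota_n=\pm.\end{cases}
\end{equation}
In the second case we call the site $n$ \emph{frozen}.

\begin{lemma}\label{lem:model}
\begin{itemize}
\item[a)] The system \eqref{eq:model} has a unique solution $\vf(\omega,Q)$. A sequence in $J^\bZ$ solving it up to errors $\delta$ is within $C\delta$ of the solution. Between two frozen sites, the solution depends only on the letters from one site to the other.
\item[b)] The functions $\vf_0$ and $\alpha_0$ are Lipschitz in $(\omega,Q)$.
\item[c)] Let $\Sigma_0=\{\omega:|\vf_n(\omega,Q_0)|\le\frac\pi2+\frac\eta2\ \forall n\}$. For $\omega\in\Sigma_0$, the function $\vf_0(\omega,\cdot)$ is $C^1$ on a fixed neighbourhood of $Q_0$. Its derivative $\partial_f\vf_0$ in any direction $f$ is jointly continuous in $(\omega,Q)$.
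\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:A}, the right side of the equation for $\vf_n$ is a $\lambda$-Lipschitz function of $(\vf_{n-1},\vf_n,\vf_{n+1})$ for the maximum norm. So \eqref{eq:model} is the fixed point equation of a contraction of $J^\bZ$. This gives a) and the Lipschitz dependence on $Q$.

If $\omega$ and $\omega'$ agree on $[-l,l]$, the differences $d_n$ of their solutions satisfy $\max_{|n|\le j}|d_n|\le\lambda\max_{|n|\le j+1}|d_n|$ for $j<l$. Hence $|d_0|\le C\lambda^l$, which proves b).

In c), the projection $\Pi$ is inactive, so the implicit function theorem applies in $\ell^\infty$. The derivative is a uniformly convergent Neumann series, each term of which depends continuously on $(\omega,Q)$.
\end{proof}

\subsection{Physical Sequences. The Depth $D$}

Put $\psi_n=\alpha_n-\vf_n$ and $q_n=q_{B_n}(\psi_n)$. Let $\ell_n$ be the segment from $q_n$ to $q_{B_{n+1}}(\alpha_n+\pi+\vf_{n+1})$, and $\tau_n$ its length. Call $\omega$ \emph{physical} if, for all $n$,
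\[
|\vf_n|\le\tfrac\pi2,\qquad \alpha_n-\alpha_{n-1}\equiv\pi+2\vf_n\pmod{2\pi},
\]
and $\ell_n$ meets the interior of no scatterer. This is a closed condition on $(\omega,Q)$. It says that the $\ell_n$ form a billiard trajectory, and that the $q_n$ list all of its nongrazing collisions and some of its tangencies.

Let $X=X(Q)$ be the subshift of physical sequences with no frozen site. The map $\pi_M(\omega)=(q_0,\vf_0)$ from $X$ to $M$ is Lipschitz. Conversely, an orbit of $T$ determines $B_n,\alpha_n,\iota_n$, and its angles solve \eqref{eq:model}. Thus each $T$-invariant measure lifts to $X$.

Define the \emph{margin} and the \emph{depth} on $\Sigma$ by
\[
m(\omega)=\min\Bigl\{\max(\cos\vf_0,0),\ \min_{B\ne B_0,B_1}\dist(\ell_0,B)\Bigr\},\qquad D=-\log m\in[0,\infty].
\]
The margin is Lipschitz. The set $X'=\{\omega\in\Sigma:m(\sigma^n\omega)>0\ \forall n\}$ is contained in $X$, and $\pi_M:X'\to M'$ is a Borel isomorphism conjugating $\sigma$ to $T$. We identify $X'$ with $M'$.

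A ray which hits a scatterer with angle $\vf$ would, if prolonged, enter it to depth at least $c\cos^2\vf$. So all rays within $c\min(m(\omega),m(\sigma\omega))^2$ of the ray of $\omega$ hit $B_1$ transversally, and touch nothing before. With the same argument in reversed time,
\begin{equation}\label{eq:dist}
\dist(\pi_M\omega,\cS_{\pm1})\ge c\min_{|j|\le1}m(\sigma^j\omega)^2,\qquad\omega\in X'.
\end{equation}

For a physical sequence, put $b_n=\frac12R_{B_n}(\psi_n)\cos\vf_n\ge0$. The radius of curvature $\rho_n$ of the unstable wave front just before collision $n$ obeys the mirror equation \cite[Chapters 3 and 4]{CM}:
\begin{equation}\label{eq:mirror}
\rho_{n+1}=\tau_n+\frac{b_n\rho_n}{b_n+\rho_n}.
\end{equation}
For $\rho_n\ge\tau_0$, the right side is $1$-Lipschitz in $b_n$ and $\lambda^2$-Lipschitz in $\rho_n$. Hence \eqref{eq:mirror} defines a Lipschitz function $\rho_0\ge\tau_0$ on $X$.

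Collision $0$ divides the angular width of the front by $\gamma=b_0/(b_0+\rho_0)$. On unstable vectors, the angular width $|d\alpha|=\mathcal K|dr|+|d\vf|$ is equivalent to the Euclidean norm. Therefore $\chi(\mu)=-\int\log\gamma\,d\mu$ when $\mu(M')=1$, and we may replace our potential by
\begin{equation}\label{eq:V}
V=t\log\gamma+g\circ\pi_M=V_0-tD',\qquad D'=-\log\cos\vf_0\in[0,D].
\end{equation}
Here $V_0$ is H\"older on $X$ and affine in $t$.

\section{Transversality}\label{sec:trans}

\subsection{The Differential of a Tangency}

Let $\cT(Q)$ be the compact set of physical sequences for which site $0$ is not frozen and $\cos\vf_0=0$.

\begin{defin}
The table $Q$ is \emph{transversal} if, for each $\omega\in\cT(Q)$, there is a tuple $f$ of trigonometric polynomials with $\partial_f\vf_0(\omega,Q)\ne0$.
\end{defin}

Fix $\omega\in\cT(Q)$. Let $n_-<0<n_+$ be the grazing sites nearest to $0$, with $n_\pm=\pm\infty$ if there is none. Write $f_n$ and $f'_n$ for the value and the derivative at $\psi_n$ of the component of $f$ belonging to $B_n$. Two vertices \emph{coincide} if they are the same point of $\mathbb T^2$.

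\begin{lemma}\label{lem:diff}
There are real numbers $y_n\ne0$, for $n\in(n_-,n_+)\setminus\{0\}$, with the following properties.
\begin{itemize}
\item[a)] If $\partial_f\vf_0=0$ for all $f$, then for each $q\in\partial Q$ the sum of the $y_n$ over the vertices $q_n$ coinciding with $q$ is zero.
\item[b)] If $n_+=\infty$ and $n>0$, then $|y_n|$ is the width at collision $n$ of the infinitesimal stable beam having width $1$ at $q_0$. If $n_-=-\infty$ and $n<0$, the same holds with the unstable beam. Here all tangencies are ignored in the propagation of beams.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\xi_n=\partial_f\alpha_n$. At a nonfrozen site $\partial_f\vf_n=\frac12(\xi_n-\xi_{n-1})$, and at a frozen site $b_n=0$. Differentiating $F=0$ with \eqref{eq:dF} therefore gives $H\xi=S$, where
\begin{align*}
(H\xi)_n&=\tau_n\xi_n+b_n(\xi_{n-1}+\xi_n)+b_{n+1}(\xi_n+\xi_{n+1}),\\
S_n&=f_n\sin\vf_n-f_n'\cos\vf_n-f_{n+1}\sin\vf_{n+1}-f'_{n+1}\cos\vf_{n+1}.
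\end{align*}
The matrix $H$ is symmetric and strictly diagonally dominant. Let $z\in\ell^1$ solve $Hz=\delta_0-\delta_{-1}$, and put $y_n=b_n(z_{n-1}+z_n)$. Then
\begin{equation}\label{eq:diff}
2\,\partial_f\vf_0=\xi_0-\xi_{-1}=\sum_nz_nS_n=\sum_n\Bigl[(z_n-z_{n-1})\sin\vf_n\,f_n-\frac{2y_n}{R_{B_n}(\psi_n)}f_n'\Bigr].
\end{equation}

Since $b_0=0$, the two halves of the system for $z$ decouple. Let $\rho^s_n=\tau_n+b_{n+1}\rho^s_{n+1}/(b_{n+1}+\rho^s_{n+1})$ be the radius of the stable front just after collision $n$. Substitution shows that
\[
z_0=\frac1{\rho^s_0},\qquad z_n=-\frac{b_n}{b_n+\rho^s_n}z_{n-1},\qquad y_n=-\rho_n^sz_n\qquad(n\ge1).
\]
Thus $|y_n|=\prod_{i=0}^{n-1}(1-\tau_i/\rho_i^s)$. This is positive for $0<n<n_+$ and zero for $n\ge n_+$, and it is the width in b). Negative indices are treated by time reversal.

If \eqref{eq:diff} vanishes on trigonometric polynomials, it vanishes on $C^1$. Let $q$ have normal angle $\psi^*$. On its scatterer take $f(\psi)=\delta\,\kappa((\psi-\psi^*)/\delta)$, where $\kappa$ is smooth and compactly supported with $\kappa'(0)=1$, and take $f=0$ on the other scatterers. Letting $\delta\to0$ gives a), by dominated convergence.
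\end{proof}

\subsection{Almost Every Table is Transversal}

\begin{proposition}\label{prop:trans}
The tables in $\cQ^k$ which are not transversal form a shy set.
\end{proposition}

\begin{proof}
\emph{Step 1: Overdetermined tables.} Consider a finite piece of trajectory with marked vertices $q_n$. These consist of all its nongrazing collisions and some of its tangencies, and $q_0$ is a tangency. Let $x$ be the oriented line carrying the trajectory at $q_0$, so that $x$ varies in a two-dimensional manifold.

For nearby pairs $(x,Q)$, follow $x$ in both directions. Reflect it at the scatterers of the nongrazing vertices, and ignore all others. This continues the nongrazing vertices. Continue a marked tangency as the nearby point of its scatterer where the tangent is parallel to the relevant line, and let $c_n$ be its signed distance to that line. The normal angles $\psi_n$ and the distances $c_n$ are $C^1$ functions of $(x,Q)$. Their derivatives in a direction $f$ depend only on the values of $f$ and $f'$ at the marked vertices.

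The \emph{constraints} of the piece are the functions $c_n$, and the functions $\psi_n-\psi_{n'}$ modulo $2\pi$ for coinciding vertices. They vanish at the initial pair. Call $Q$ \emph{overdetermined} if some piece has three constraints with linearly independent differentials.

In that case, choose trigonometric polynomials $f_1,\dots,f_d$ so that the differentials remain independent on the span of the $x$-directions and the $f_i$. This persists on a neighbourhood of $(x,Q)$. There, in each slice parallel to this span, the common zeros form a $C^1$ manifold of dimension $d+2-3$. Its projection to $\bR^d$ is null. The projection of the whole zero set to the space of tables is an $F_\sigma$ set, so it is shy. There are countably many combinatorial types of pieces, and the spaces are separable. Hence overdetermined tables form a shy set.

\smallskip\noindent
\emph{Step 2: A table is overdetermined if it has a trajectory with three tangencies, or a periodic trajectory with a tangency.} In both cases there is a piece which has $q_0$ as an inner vertex, and in which each end vertex is a marked tangency or coincides with an inner vertex. Suppose that its vertices occupy $v$ distinct points of $\mathbb T^2$.

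The differentials of the constraints are linear forms on a space of dimension $2+2v$, whose coordinates are the variation $\dot x$ and the values of $f,f'$ at these points. Let $Y$ be their common kernel. On $Y$, each of the $v$ points has a well-defined velocity
\[
\dot q=f\,e+(f'+R\dot\psi)e^\perp ,
\]
and each segment passes through its two vertices to first order.

The resulting linear map $Y\to\bR^{2v}$ is injective. Indeed, if all velocities vanish, then all lines are fixed to first order, so $\dot x=0$. At each of the $v$ points the normal is determined by the adjacent lines, so $\dot\psi=0$. Hence $f=f'=0$ there.

The map is not surjective, because $q_{-1},q_0,q_1$ must stay collinear to first order. This is a nontrivial condition since $q_0$ coincides with neither $q_{-1}$ nor $q_1$. (Otherwise the segment between them would project to a closed line avoiding the interiors of all scatterers.) Thus $\dim Y\le2v-1$, and the constraints have rank at least $3$.

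\smallskip\noindent
\emph{Step 3: A nontransversal table is overdetermined.} Let $\omega\in\cT(Q)$ satisfy $\partial_f\vf_0=0$ for all $f$. By Step 2, we may assume that one of $n_\pm$ is infinite and that the trajectory is not periodic. The vertices $q_n$, $n_-<n<n_+$, then occupy infinitely many points of $\mathbb T^2$. Otherwise some segment would repeat, and the trajectory would be periodic.

Let $J_0\subset(n_-,n_+)$ be a finite interval containing $0$, and containing the finite side of $(n_-,n_+)$ if there is one. Choose a point $q$, with normal angle $\psi^*$, which is visited at a time in $(n_-,n_+)$ but at no time in $J_0$. By Lemma~\ref{lem:diff}(a), it is visited at least twice. We find two visits $n,n'$ and a direction $f$ with
\begin{equation}\label{eq:new}
\partial_f(\psi_n-\psi_{n'})\ne0 .
\end{equation}
Here $x$ is held fixed, and $f=f'=0$ at all points other than $q$ of the piece spanning $J_0$, $n$ and $n'$.

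Suppose first that two visits lie on the same side of $0$. Let $n,n'$ be the two nearest to $0$ on that side, with $|n|<|n'|$. Take $f(\psi^*)=0$ and $f'(\psi^*)=1$. To first order, this turns the normal at $q$ without displacing the boundary there. So $q_n$ does not move, and the ray continuing from it turns. A beam issued from a point never refocuses in a dispersing billiard. Hence $q_{n'}$ moves along the boundary, and \eqref{eq:new} holds.

Otherwise there are exactly two visits $n'<0<n$, and $n_\pm=\pm\infty$. Take $f(\psi^*)=1$ and $f'(\psi^*)=0$. The incoming ray at $n$ and the outgoing ray at $n'$ do not move, so
\[
R(\psi^*)\,\partial_f(\psi_n-\psi_{n'})=-\tan\vf_n-\tan\vf_{n'} .
\]
This proves \eqref{eq:new} unless $\vf_{n'}=-\vf_n$. In that case the trajectory is invariant under a time reversal exchanging the two visits. The centre of the reversal is a perpendicular collision, so the instant $t_0$ of the tangency $q_0$ is sent to an instant $t_0'\ne t_0$. The reversal exchanges stable and unstable beams. By Lemma~\ref{lem:diff}(b), $|y_n|$ and $|y_{n'}|$ are thus the widths at collision $n$ of the stable beams of width $1$ at $t_0$ and at $t_0'$. The width of a stable beam is strictly decreasing in time. Hence $|y_n|\ne|y_{n'}|$, which contradicts Lemma~\ref{lem:diff}(a).

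The direction $f$ affects no constraint of the piece indexed by $J_0$. Enlarge $J_0$ to contain $n$ and $n'$, and repeat the construction twice. We obtain three constraints and three directions whose matrix of derivatives is triangular with nonzero diagonal.
\end{proof}

\subsection{Three Near-Tangencies}

Consider a family $Q_s=Q+\sum_{i=1}^ds_if_i$, with $s$ in a cube $S$ centred at $0$. For $K\ge0$, let $\cP(K)$ be the partition of $S$ into cubes obtained by halving the sides $\lfloor K/\log2\rfloor$ times.

For nonempty words $u,u'$ over $\cA$, let $E(u,u',K)$ be the set of $s\in S$ for which some $\omega\in X(Q_s)$ satisfies
\[
\omega_{[-|u|,0)}=u,\qquad\omega_{[0,|u'|)}=u',\qquad D(\sigma^n\omega)\ge K\quad\text{for }n=-|u|,\ 0,\ |u'| .
\]
The next lemma is the only geometric input to Proposition~\ref{prop:tame}. Its constants do not depend on the lengths of the words.

\begin{lemma}\label{lem:three}
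Let $Q_0$ be transversal. There are a neighbourhood $\cU$ of $Q_0$, trigonometric polynomials $f_1,\dots,f_d$, a cube $S$ and constants $K_*,C_*$ with the following property. Let $Q\in\cU$, $K'\ge K\ge0$ and $K'\ge K_*$. Then, for all $u,u'$ and within each cube of $\cP(K)$, the proportion of cubes of $\cP(K')$ which meet $E(u,u',K')$ is at most $C_*e^{-(K'-K)}$.
\end{lemma}

\begin{proof}
Let $s$ and $\omega$ be as in the definition of $E(u,u',K')$. At each of the three times $n$, either $\cos\vf_n\le e^{-K'}$, or $\ell_n$ passes within $e^{-K'}$ of a scatterer $B^*\ne B_n,B_{n+1}$. Select one such near-tangency at each time.

For a near-tangency of the second kind, insert $B^*$ in the chain between $B_n$ and $B_{n+1}$. Give it the angle $\pm\frac\pi2$ corresponding to the side on which it is passed. Choose the integers $\iota$ at the affected sites to fit the direction of $\ell_n$, which lies modulo $2\pi$ in the intervals $I$ of both new pairs. On both new pairs $|F|\le e^{-K'}$. Finally, freeze the first and third selected sites, and put the origin at the second. Call the resulting sequence $\omega^*\in\Sigma$.

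By Lemma~\ref{lem:A}, the true angles solve the system of $\omega^*$ up to errors $Ce^{-K'}$. By Lemma~\ref{lem:model}(a), the solution for $\omega^*$ is within $Ce^{-K'}$ of the true angles. In particular, for one choice of sign,
\begin{equation}\label{eq:small}
|\vf_0(\omega^*,Q_s)\mp\tfrac\pi2|\le Ce^{-K'} .
\end{equation}
Because of the frozen sites, the function $\vf_0(\omega^*,\cdot)$ depends only on $u,u'$ and on boundedly many further choices.

If $\cU$ and $S$ are small and $K_*$ is large, then $\omega^*\in\Sigma_0$. Moreover, as $Q_s\to Q_0$ and $K'\to\infty$, every limit point of such sequences belongs to $\cT(Q_0)$. Now use transversality, compactness of $\cT(Q_0)$ and Lemma~\ref{lem:model}(c). They provide $f_1,\dots,f_d$ and $c>0$ such that each sequence in $\Sigma_0$ near $\cT(Q_0)$ has an index $i$ with $|\partial_{f_i}\vf_0|\ge c$ throughout a fixed neighbourhood of $Q_0$. After shrinking $\cU$ and $S$ and increasing $K_*$, this applies to all our $\omega^*$.

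Thus the cubes of $\cP(K')$ meeting $E(u,u',K')$ are covered by boundedly many sets of the form \eqref{eq:small}, with a larger constant. Each of these meets every line parallel to some coordinate axis in length at most $Ce^{-K'}$. The cubes of $\cP(K)$ have sides comparable to $e^{-K}$, so Fubini's theorem ends the proof.
\end{proof}

\section{Entropy and Depth (Proof of Theorem \ref{thm:usc})}\label{sec:entropy}

\subsection{Tame Tables}

A \emph{predictor} of order $L$ is a family $\bp(\cdot\,|\,v)$, $v\in\cA^L$, of positive rational probability vectors on $\cA$. There are countably many predictors. For an invariant probability measure $\nu$ on $\Sigma$, put
\[
H(\nu,\bp)=-\int\log\bp(\omega_0\,|\,\omega_{-L}\cdots\omega_{-1})\,d\nu .
\]
This is continuous in $\nu$, and $\inf_\bp H(\nu,\bp)=h_\nu$.

\begin{defin}
A table is \emph{tame} if, for some choice of the model of Section~\ref{sec:model}, the following holds. For all $a\in(0,\frac12)$, $\ve>0$ and $\bp$, there is $K$ such that
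\begin{equation}\label{eq:tame}
h_\nu+a\int(D-K)^+\,d\nu\le H(\nu,\bp)+\ve
\end{equation}
for every invariant probability measure $\nu$ on $X$.
\end{defin}

\begin{proposition}[Entropy Cost of Near-Tangencies]\label{prop:tame}
Almost every table in $\cQ^k$ is tame.
\end{proposition}

The idea is to cut an orbit at the times where its depth exceeds a given level, and to encode pairs of consecutive pieces. When the level rises by $\Delta$, Lemma~\ref{lem:three} shortens the code of each remaining pair by almost $\Delta$, for a typical table. Some cuts disappear as the level rises, but the codes of the adjacent pieces can be merged at bounded cost.

\begin{proof}
By Proposition~\ref{prop:trans} and separability, it suffices to work in a neighbourhood $\cU$ given by Lemma~\ref{lem:three}, with a fixed model.

The tame tables form a Borel subset of $\cU$. Indeed, replace $D$ by $\min(D,n)$ in \eqref{eq:tame}. The difference of the two sides is then upper semicontinuous on the closed set of pairs $(Q,\nu)$ with $\nu(X(Q))=1$. So its maximum over $\nu$ is upper semicontinuous in $Q$, and tameness is a countable combination of inequalities for these maxima.

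It remains to fix $Q\in\cU$ and show that $Q_s$ is tame for Lebesgue almost every $s\in S$. Fix a predictor $\bp$ of order $L$, a rational $\ve\in(0,\frac14)$ and an integer $K\ge K_*$. Put
\[
K_{-1}=0,\qquad K_j=(1+\ve)^jK,\qquad\Delta_j=K_j-K_{j-1}\ge\ve K\qquad(j\ge0).
\]

\smallskip\noindent
\emph{Step 1: Measures on pairs of words.} We construct measures $p_j$ and $\hat p_j$ of mass at most $1$ on pairs of nonempty words. They depend on $s$ only through the cube of $\cP(K_j)$ containing it. We use the convention $0/0=0$.

For a word $u=a_1\cdots a_n$, let
\[
p^0(u)=\frac{(\#\cA)^{-\min(n,L)}}{n(n+1)}\prod_{i=L+1}^n\bp(a_i\,|\,a_{i-L}\cdots a_{i-1}),\qquad\hat p_{-1}(u,u')=p^0(u)p^0(u').
\]
Suppose that $\hat p_{j-1}$ is defined. Let $I_j(u,u')$ be $1$ if the cube of $\cP(K_j)$ containing $s$ meets $E(u,u',K_j)$, and $0$ otherwise. Set
\[
Z_j(s)=\sum_{u,u'}\hat p_{j-1}(u,u')I_j(u,u'),\qquad p_j=\frac{\hat p_{j-1}I_j}{Z_j(s)},\qquad\bar p_j(u)=\sum_{u'}p_j(u,u').
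\]
Then define
\begin{equation}\label{eq:merge}
\hat p_j(v,v')=\sum2^{-l-l'}\ \prod_{i=1}^{l-1}\bar p_j(u_i)\ \cdot\ p_j(u_l,u_1')\ \cdot\ \prod_{i=1}^{l'-1}\frac{p_j(u_i',u'_{i+1})}{\bar p_j(u'_i)},
\end{equation}
where the sum runs over all factorisations $v=u_1\cdots u_l$ and $v'=u_1'\cdots u'_{l'}$ into nonempty words. For fixed $l$ and $l'$, sum over $u'_{l'},\dots,u_2'$ in this order, and then over the remaining words. The result is at most $2^{-l-l'}$. So $\hat p_j$ has mass at most $1$.

\smallskip\noindent
\emph{Step 2: Choice of parameters.} Since $\hat p_{j-1}$ is constant on the cubes of $\cP(K_{j-1})$, Lemma~\ref{lem:three} shows that the mean of $Z_j$ over $S$ is at most $C_*e^{-\Delta_j}$. By Markov's inequality,
\begin{equation}\label{eq:Z}
Z_j(s)\le e^{-(1-\ve)\Delta_j}\qquad\forall j\ge0
\end{equation}
holds outside a set of relative measure at most $C_*\sum_je^{-\ve\Delta_j}$. This tends to $0$ as $K\to\infty$. Hence, for almost every $s$ and all $(\bp,\ve)$, there are arbitrarily large $K$ for which \eqref{eq:Z} holds. Fix such $s$ and $K$.

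\smallskip\noindent
\emph{Step 3: Four inequalities.} Both sides of \eqref{eq:tame} respect the ergodic decomposition, so let $\nu$ be an ergodic measure on $X(Q_s)$. A time $n$ has \emph{level $j$} if $D(\sigma^n\omega)\ge K_j$. Put $\theta_j=\nu(D\ge K_j)$. If $\theta_0=0$, then \eqref{eq:tame} follows from $h_\nu\le H(\nu,\bp)$.

Let $\theta_j>0$. The times of level $j$ cut almost every $\omega$ into finite words, which we call \emph{$j$-pieces}. Each such time is the first position of a piece. If $0$ has level $j$, let $u_j^-$ and $u_j^+$ be the pieces before and after this cut. Define
\[
\cI_j=-\int_{D\ge K_j}\log p_j(u_j^-,u_j^+)\,d\nu,\qquad\cI_j'=-\int_{D\ge K_j}\log\hat p_{j-1}(u_j^-,u_j^+)\,d\nu .
\]
These are the time averages of nonnegative costs attached to the times of level $j$. We claim that, whenever the terms are defined,
\begin{align}
\cI_0'&\le2H(\nu,\bp)+\ve+C\theta_0,\label{eq:I1}\\
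\cI_j&\le\cI_j'-(1-\ve)\Delta_j\theta_j,\label{eq:I2}\\
\cI'_{j+1}&\le\cI_j+2\theta_j\log2,\label{eq:I3}\\
2h_\nu&\le\cI_j,\label{eq:I4}
\end{align}
where $C$ depends only on $\cA$, $L$ and $\ve$.

For \eqref{eq:I1}, note that $-\log p^0(u)$ is at most $C+\ve|u|/2$ plus the sum of $-\log\bp(\omega_n\,|\,\omega_{n-L}\cdots\omega_{n-1})$ over the positions $n$ of the piece $u$. Each piece belongs to two pairs, and Kac's formula gives the claim.

For \eqref{eq:I2}, we have $s\in E(u_j^-,u_j^+,K_j)$ by definition. So $I_j(u_j^-,u_j^+)=1$, and \eqref{eq:Z} applies.

For \eqref{eq:I3}, factor each $(j+1)$-piece into $j$-pieces, and keep only this term of \eqref{eq:merge}. Consider a time of level $j$, with adjacent $j$-pieces $u,u'$. If it has level $j+1$, it contributes the central factor $p_j(u,u')$ once. Otherwise it is interior to a $(j+1)$-piece. It then contributes $\bar p_j(u)$ to the pair in which that piece is on the left, and $p_j(u,u')/\bar p_j(u)$ to the pair in which it is on the right. The product is again $p_j(u,u')$. Finally, each $j$-piece contributes two factors $\frac12$. Taking logarithms and averaging over time proves \eqref{eq:I3}.

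For \eqref{eq:I4}, we may assume $\cI_j<\infty$. The sequence of $j$-pieces determines $\omega$. So the partition according to $u_j^+$ generates for the first return map to $\{D\ge K_j\}$, whose entropy is $h_\nu/\theta_j$ by Abramov's formula. Twice this entropy is at most the Shannon entropy of the pair $(u_j^-,u_j^+)$. As $p_j$ has mass at most $1$, the latter is at most $\cI_j/\theta_j$.

\smallskip\noindent
\emph{Step 4: Conclusion.} Take $K$ so large that $C+2\log2\le\ve^2K$. Combine \eqref{eq:I1}--\eqref{eq:I4} up to any index $j$ with $\theta_j>0$, and take the supremum over such $j$. This gives
\[
2h_\nu+(1-2\ve)\sum_{j\ge0}\Delta_j\theta_j\le2H(\nu,\bp)+\ve .
\]
On the set $\{D\ge K\}$ we have $\sum_j\Delta_j1_{D\ge K_j}\ge D/(1+\ve)$. Hence \eqref{eq:tame} holds with $a=(1-2\ve)/(2+2\ve)$. Since $\ve$ is arbitrarily small, $Q_s$ is tame.
\end{proof}

\subsection{Semicontinuity and Uniform Integrability}

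For the rest of the paper, $Q$ is a fixed tame table. Applying \eqref{eq:tame} with any one predictor gives
\begin{equation}\label{eq:bounded}
\sup_\nu\int D\,d\nu<\infty .
\end{equation}
So every invariant measure on $X$ is carried by $X'$, and the invariant measures of $(X,\sigma)$ and $(M,T)$ correspond bijectively. With $V$ from \eqref{eq:V}, put $\cF(\nu)=h_\nu+\int V\,d\nu$. Then $P(t,g)=\sup_\nu\cF(\nu)$ is finite for all real $t$, which is Theorem~\ref{thm:main}(a).

\begin{proposition}\label{prop:usc}
Let $t>-\frac12$. There is $c>0$ such that, if $\nu_j\to\nu$ weakly on $X$ and $\cF(\nu_j)$ converges, then
\[
\lim_j\cF(\nu_j)+c\lim_{K\to\infty}\limsup_j\int(D-K)^+\,d\nu_j\le\cF(\nu).
\]
In particular, equilibrium states exist. If $\cF(\nu_j)\to P(t,g)$, then $\nu$ is an equilibrium state and the double limit is zero.
\end{proposition}

\begin{proof}
Put $t^-=\max(-t,0)$, choose $a\in(t^-,\frac12)$, and let $c=a-t^-$. The function $V_K=V_0-t\min(D',K)$ is continuous on $X$, and $V\le V_K+t^-(D-K)^+$. Given $\ve>0$, choose $\bp$ with $H(\nu,\bp)\le h_\nu+\ve$. For all large $K$, \eqref{eq:tame} gives
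\[
\cF(\nu_j)+c\int(D-K)^+\,d\nu_j\le\int V_K\,d\nu_j+H(\nu_j,\bp)+\ve .
\]
As $j\to\infty$, the right side tends to at most $\int V_K\,d\nu+h_\nu+2\ve$. Now let $K\to\infty$, using \eqref{eq:bounded} and dominated convergence, and then let $\ve\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:usc}]
By Proposition~\ref{prop:tame}, it suffices to treat tame tables. The first two claims follow from \eqref{eq:dist}, \eqref{eq:V} and \eqref{eq:bounded}. Suppose that $\mu_j\to\mu$ on $M$. Since $\pi_M$ is continuous, any limit point of the lifts of $\mu_j$ projects to $\mu$, and so it is the lift of $\mu$. Apply Proposition~\ref{prop:usc} with $g=0$.
\end{proof}

\begin{remark}\label{rem:tstar}
On $X'$ we have $\rho_0>\tau_{\min}$ and $b_0\le1/(2\mathcal K_{\min})$, so $\gamma<\Lambda^{-1}$. The function $\nu\mapsto\int\log\gamma\,d\nu$ is upper semicontinuous, and hence attains its maximum. Thus $\inf_\mu\chi(\mu)>\log\Lambda$. Since entropies are bounded, $t_*<\infty$ for every tame table.
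\end{remark}

\section{Properties of $\mu_{t,g}$ (Proof of Theorem \ref{thm:main})}\label{sec:eq}

Fix $t>-\frac12$ and $g$, and write $P=P(t,g)$. We use three standard facts about Sinai billiards.
\begin{itemize}
\item[(B1)] The measure $\musrb$ is mixing \cite[Chapter 6]{CM}.
\item[(B2)] If $x\in M'$ and $\log\dist(T^nx,\cS_{\pm1})=o(|n|)$, then $x$ is interior to a local stable manifold and to a local unstable manifold \cite[\S4.12]{CM}.
\item[(B3)] For any local unstable manifold $W$ and local stable manifold $W'$, there are $n\ge1$ and $z\in W\setminus\cS_n$ with $T^nz\in W'$. This follows from \cite[Lemmas 7.87 and 7.90]{CM}; see the proof of \cite[Proposition 3.14]{BD2}.
\end{itemize}

We also use the theory of the full shift on a countable alphabet $\cE$ \cite{BS,MU,Sa}. Let $U:\cE^{\mathbb N}\to\bR$ oscillate by at most $C\vartheta^j$ on cylinders of length $j\ge1$, where $\vartheta<1$. Its pressure $p(U)$ is the supremum of its pressures on finite subalphabets. It is finite exactly when $\sum_{w\in\cE}\exp\sup_{[w]}U<\infty$, and then the following hold.
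\begin{itemize}
\item[(S1)] There is a unique invariant Gibbs measure. Its logarithmic Jacobian has exponentially decaying oscillations, as $U$ does. An invariant measure of finite entropy with $\int U>-\infty$ satisfies $h+\int U\le p(U)$, and equality forces it to be the Gibbs measure.
\item[(S2)] The number $e^{p(U)}$ is the spectral radius, and a simple isolated eigenvalue, of the transfer operator on bounded H\"older functions.
\end{itemize}

\subsection{Rectangles and Loops}

Let $\rr(\omega)$ be the least $l\ge0$ such that $m\ge\lambda^{l/2}$ at all points of $\Sigma$ agreeing with $\omega$ on $[-l,l]$. Since $m$ is Lipschitz,
\begin{equation}\label{eq:r}
cD\le\rr\le C(1+D).
\end{equation}
Define the compact sets
\[
\Gamma_N=\{\omega\in\Sigma:\rr(\sigma^n\omega)\le N+|n|\ \ \forall n\in\bZ\}\subset X'.
\]
A \emph{rectangle of order $N$} is a set $\cR=\{\omega\in\Gamma_N:\omega_{[-N,N]}=v\}$, where $v$ is a word.

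Call $\omega\in X'$ \emph{tempered} if $\rr(\sigma^n\omega)=o(|n|)$. By \eqref{eq:bounded} and \eqref{eq:r}, every invariant measure is carried by tempered points. A tempered point satisfies $\rr(\sigma^n\omega)\le C+|n|/4$. Therefore, for all large $N$,
\begin{equation}\label{eq:temp}
\sigma^j\omega\in\Gamma_N\qquad\text{whenever }|j|\le2N .
\end{equation}

\begin{lemma}\label{lem:splice}
\begin{itemize}
\item[a)] Let $\omega,\omega'$ belong to a rectangle $\cR$ of order $N$. Let $\zeta$ equal $\omega$ on $(-\infty,N]$ and $\omega'$ on $[-N,\infty)$. Then $\rr(\sigma^n\zeta)$ equals $\rr(\sigma^n\omega)$ for $n\le0$, and $\rr(\sigma^n\omega')$ for $n\ge0$. In particular, $\zeta\in\cR$.
\item[b)] Let $\omega,\omega'\in\Gamma_N\cap\sigma^{-l}\Gamma_N$ agree on $[-N,l+N]$. Let $\cR'$ be a rectangle of order $N'\le N$, and let $N-N'\le j\le l-(N-N')$. Then $\sigma^j\omega\in\cR'$ if and only if $\sigma^j\omega'\in\cR'$.
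\end{itemize}
\end{lemma}

\begin{proof}
The value $\rr(\sigma^n\omega)$ is determined by the letters within that distance of $n$. In a), for $n\le0$ these letters lie in $(-\infty,N]$, and the case $n\ge0$ is symmetric.

In b), for $0\le n\le l$ we have $\rr(\sigma^n\omega)\le N+\min(n,l-n)$. So the values for $\omega$ and $\omega'$ agree. For $n<0$, both values are at most $N+|n|\le N'+|n-j|$, and likewise for $n>l$. Hence the conditions defining $\cR'$ at time $j$ are the same for both sequences.
\end{proof}

Fix a rectangle $\cR$ of order $N$. A \emph{loop} of length $n(w)=l$ is a word $w=\omega_{[-N,l+N]}$, where $\omega\in\cR$ has first return time $l$ to $\cR$. Let $\cE$ be the set of loops.

By Lemma~\ref{lem:splice}(a) and compactness, any bi-infinite sequence of loops can be glued along their end words to give a point of $\cR$. By Lemma~\ref{lem:splice}(b) with $\cR'=\cR$, this point returns to $\cR$ exactly at the gluing times. Thus the first return map, on the points of $\cR$ returning infinitely often in both directions, is the full shift on $\cE^\bZ$.

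Let $\bar V=\sum_{i<n(w_0)}V\circ\sigma^i$ be the induced potential. Suppose that two points have the same loops $w_{-j},\dots,w_j$, where $j\ge0$. For $0\le i<n(w_0)$, put $i^*=\min(i,n(w_0)-i)$. The two sequences agree within distance $N+j+i^*$ of time $i$, and both have $\cos\vf_i\ge\lambda^{(N+i^*)/2}$. So their values of $D'\circ\sigma^i$ differ by at most $C\lambda^{j+i^*/2}$. Since $V_0$ is H\"older, their values of $\bar V$ differ by at most $C\vartheta^j$, for some $\vartheta<1$.

By Sinai's lemma, $\bar V$ is then cohomologous, through a bounded H\"older function, to a one-sided potential with exponentially decaying oscillations. This potential is still affine in $t$. We denote it by $\bar V$ too.

\begin{lemma}\label{lem:gibbs}
Let $\mu$ be an ergodic equilibrium state with $\mu(\cR)>0$. Then $p(\bar V-Pn)=0$, and the normalised restriction of $\mu$ to $\cR$ is the natural extension of the Gibbs measure of $\bar V-Pn$.
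\end{lemma}

\begin{proof}
An invariant measure on finitely many loops is induced by an invariant measure $\nu$ on $X$, and $\cF(\nu)\le P$. By the formulas of Abramov and Kac, $p(\bar V-Pn)\le0$. By the same formulas, the measure induced by $\mu$ has finite entropy and satisfies $h+\int(\bar V-Pn)=0$. Apply (S1).
\end{proof}

\subsection{Uniqueness}

Fix a rectangle $\cR_*$, of order $N_*$, with $\musrb(\cR_*)>0$. It exists by \eqref{eq:temp}, and it does not depend on $t$ or $g$.

\begin{proposition}\label{prop:unique}
Every ergodic equilibrium state $\mu$ satisfies $\mu(\cR_*)>0$. Consequently, the equilibrium state is unique.
\end{proposition}

\begin{proof}
There are countably many rectangles. So we can choose a tempered point $\omega$ whose orbit meets only rectangles of positive $\mu$-measure. Choose a point $y$ with the same properties for $\musrb$. By \eqref{eq:dist} and (B2), both points have stable and unstable manifolds.

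By (B3), there is $z\in X'$ which agrees with $\omega$ in the far past, and with a shift of $y$ in the far future. Likewise there is $z'\in X'$ which agrees with $y$ in the far past, and with a shift of $\omega$ in the far future. Since $m$ is Lipschitz, $z$ and $z'$ are tempered.

Take $N\ge N_*$ large. By \eqref{eq:temp}, the points
\[
\sigma^{-2N}z,\qquad\sigma^{2N}z,\qquad\sigma^{-2N}z',\qquad\sigma^{2N}z'
\]
lie in rectangles $\cR_1,\cR_2,\cR_3,\cR_4$ of order $N$. The orbit of $\omega$ meets $\cR_1$ and $\cR_4$, and the orbit of $y$ meets $\cR_2$ and $\cR_3$. By ergodicity of $\musrb$, some orbit segment goes from $\cR_2$ to $\cR_3$ and visits $\cR_*$ at least $N$ steps from either end. By ergodicity of $\mu$, some orbit segment goes from $\cR_4$ to $\cR_1$.

Use Lemma~\ref{lem:splice}(a) to join these two segments with those of $z$ and $z'$. We obtain a finite string of loops of $\cR_1$. By Lemma~\ref{lem:splice}(b), every point following this string visits $\cR_*$. By Lemma~\ref{lem:gibbs} for $\cR_1$, these points have positive $\mu$-measure. Hence $\mu(\cR_*)>0$.

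Lemma~\ref{lem:gibbs} for $\cR_*$ now determines $\mu$. Almost all ergodic components of an equilibrium state are equilibrium states, so uniqueness follows.
\end{proof}

From now on $\mu=\mu_{t,g}$, and $\cE$ is the set of loops of $\cR_*$.

\subsection{Exponential Tails and Mixing}

\begin{proposition}\label{prop:tails}
Let $\Phi_l(t)=\sum_{n(w)=l}\exp\sup_{[w]}\bar V$. Then $\limsup_{l\to\infty}\frac1l\log\Phi_l(t)<P$.
\end{proposition}

\begin{proof}
Suppose not, and choose $l_j\to\infty$ with $\liminf_jl_j^{-1}\log\Phi_{l_j}(t)\ge P$. On the finitely many loops of length $l_j$, take the Bernoulli measure with weights proportional to $\exp\sup_{[w]}\bar V$. It is induced by an invariant measure $\nu_j$ on $X$ with
\[
\nu_j(\cR_*)=1/l_j,\qquad\cF(\nu_j)\ge(\log\Phi_{l_j}(t)-C)/l_j .
\]
Thus $\cF(\nu_j)\to P$. By Propositions~\ref{prop:usc} and \ref{prop:unique}, $\nu_j\to\mu$. With \eqref{eq:r}, we also get
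\[
\lim_{K\to\infty}\limsup_j\int(\rr-K)^+\,d\nu_j=0 .
\]

Let $G_K\supset\cR_*$ be the set of $\omega\in X$ which have the central word of $\cR_*$, and satisfy $\rr(\sigma^n\omega)\le N_*+|n|$ for $|n|\le K$. It is open and closed in $X$. By invariance,
\[
\nu_j(G_K)\le\nu_j(\cR_*)+\sum_{|n|>K}\nu_j(\rr>N_*+|n|)\le\frac1{l_j}+2\int(\rr-K)^+\,d\nu_j .
\]
Letting $j\to\infty$ and then $K\to\infty$ gives $\mu(\cR_*)=0$. This contradicts Proposition~\ref{prop:unique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Existence, uniqueness and adaptedness have been proved. A typical orbit of $\musrb$ returns to $\cR_*$ and is not periodic, so $\cE$ has at least two elements. The Gibbs measure therefore has positive entropy, and so does $\mu$. Being ergodic, $\mu$ has no atoms.

Each nonempty open subset of $M$ contains the image of a cylinder of positive $\musrb$-measure. The word of this cylinder occurs in a finite string of loops, again by ergodicity of $\musrb$. Hence $\mu$ has full support.

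By the Gibbs property and Proposition~\ref{prop:tails}, the return time to $\cR_*$ has exponential tails. By (B1), $\cR_*\cap\sigma^{-l}\cR_*\ne\emptyset$ for all large $l$. So the lengths of loops have greatest common divisor $1$. Young's theorem \cite[Theorem 3]{Y} then gives exponential decay of correlations on the one-sided tower over $\cE^{\mathbb N}$.

A H\"older function on $M$ lifts to a H\"older function on $X$, which is within $C\vartheta^j$ of a function of $\omega_{[-j,j]}$. After composition with $\sigma^j$, the latter is a function on the one-sided tower, of Lipschitz norm at most $C^j$. So correlations at time $l$ are bounded by $C\vartheta^j+C^j\vartheta_1^l$, for some $\vartheta_1<1$. Taking $j$ to be a small multiple of $l$ ends the proof.
\end{proof}

\subsection{Analyticity}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Fix $t_0>-\frac12$, and write $\bar V_t=\bar V_{t_0}+(t-t_0)\bar W$. Repeating one loop $w$ gives a periodic orbit. Applying \eqref{eq:bounded} to it, and using bounded oscillation, gives $|\bar W|\le Cn$. With Proposition~\ref{prop:tails}, this shows that
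\[
\sum_{w\in\cE}\ \sup_{[w]}\bigl|e^{\bar V_t-sn}\bigr|
\]
converges uniformly for $(t,s)$ in a complex neighbourhood of $(t_0,P(t_0,g))$. The oscillation bounds are also uniform there. So the transfer operator of $\bar V_t-sn$ is holomorphic in $(t,s)$.

By (S2) and analytic perturbation theory, $p(\bar V_t-sn)$ is real analytic near $(t_0,P(t_0,g))$. Its derivative in $s$ is at most $-1$, because $n\ge1$. By Lemma~\ref{lem:gibbs} and Proposition~\ref{prop:unique}, it vanishes at $s=P(t,g)$ for every $t>-\frac12$. The function $P(\cdot,g)$ is finite and convex, hence continuous. The implicit function theorem shows that it is analytic near $t_0$.

Finally, $P(t,g)\ge P(t_0,g)-(t-t_0)\chi(\mu_{t_0,g})$ for all $t$. Therefore $\partial_tP(t_0,g)=-\chi(\mu_{t_0,g})$.
\end{proof}

\end{document}
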